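\documentclass[11pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{result}[proposition]{Result}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sym}{\mathbb S}
\newcommand{\Q}{\mathcal Q}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\Z}{\mathcal Z}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\sH}{\mathsf H}
\newcommand{\se}{\mathsf e}
\newcommand{\bxi}{\boldsymbol\xi}
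\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\itr}{int}
\DeclareMathOperator{\err}{err}

\title[Martingale characteristics]{Martingale characteristics for Hamilton--Jacobi equations from spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen showed that the viscosity solution of the Hamilton--Jacobi equation of a non-convex vector spin glass is an average of affine solutions, and left open the corresponding formula for its derivatives. We prove a stronger, pathwise representation. From every point there issues a random backward characteristic whose momentum and energy are martingales, and whose action gives the solution almost surely. The mean of the martingale can be any generalized gradient of the solution. This yields the envelope formula for the derivatives at every point of Gateaux differentiability, with a compactly supported measure and without smoothness of the initial condition. For quadratic nonlinearities, the representation characterizes the viscosity solution.

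The randomness cannot be removed. For a spin glass with four spin values in $\R^2$, we find an open set on which no classical characteristic carries the value of the viscosity solution. In the same model, the limit free energy is strictly larger than the viscosity solution at some temperature. This disproves the conjecture that the two agree for all vector spin glasses.
\end{abstract}

\maketitle

\section{Introduction}

Sections~\ref{s.background} and~\ref{s.approach} recall the models and the equation attached to them. Section~\ref{s.informal} describes the envelope representation of~\cite{Chen} and gives informal versions of our results. Related works and the plan of the paper follow in Sections~\ref{s.related} and~\ref{s.outline}.

\subsection{Background on spin glass}\label{s.background}

Fix $D\in\N$ and a nonzero finite measure $\mu$ on the unit ball of $\R^D$. A configuration of $N$ spins is a matrix $\sigma\in\R^{D\times N}$, with one column for each spin. Let $H_N$ be a centered Gaussian field with covariance
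\[
\E[H_N(\sigma)H_N(\sigma')]=N\xi(\sigma\sigma'^\intercal/N),
\]
where $\xi:\R^{D\times D}\to\R$ is given by a convergent power series. For $t\ge0$, the free energy is
\begin{equation}\label{e.FN}
F_N(t,0)=-\frac1N\E\log\int\exp\Big(\sqrt{2t}H_N(\sigma)-tN\xi(\sigma\sigma^\intercal/N)\Big)\dd\mu^{\otimes N}(\sigma).
\end{equation}
If $\xi$ is convex on positive semi-definite matrices, which is always so for $D=1$, the limit of~\eqref{e.FN} is given by a Parisi formula \cite{Guerra,Talagrand,Panchenko,CM}. We are concerned with general $\xi$.

\subsection{Hamilton--Jacobi equation approach}\label{s.approach}

Let $\Sym^D$ be the space of symmetric $D\times D$ matrices, with the entry-wise inner product $a\cdot b$, and let $\Sym^D_+$ be the positive semi-definite cone. Let $\Q$ be the set of right-continuous paths $q:[0,1)\to\Sym^D_+$ with increments in $\Sym^D_+$, and let $\Q_2=\Q\cap L^2$. Adding to~\eqref{e.FN} an external field indexed by a Ruelle cascade, with covariance $q$, defines an enriched free energy $F_N(t,q)$. Its value $\psi=F_N(0,\cdot)$ at time zero does not depend on $N$. With $\bxi(p)=\int_0^1\xi(p(u))\dd u$, the equation
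\begin{equation}\label{e.hj}
\partial_tf-\bxi(\nabla f)=0\quad\text{on }[0,\infty)\times\Q_2,\qquad f(0,\cdot)=\psi,
\end{equation}
has a unique Lipschitz viscosity solution $f$ \cite{CX}. Mourrat proved that $\liminf_N F_N\ge f$, and his works \cite{M22,M21,M23} led to the conjecture
\begin{equation}\label{e.conj}
\lim_{N\to\infty}F_N(t,0)=f(t,0)\qquad\text{for every }t\ge0.
\end{equation}

There has been much progress in 2026. The identity~\eqref{e.conj} holds for multi-species models with centered Ising spins \cite{CIM} or spherical spins \cite{CMsph}, and for bipartite models with one centered Ising layer \cite{CMperc}. Ho~\cite{Ho} proved that $F_N$ always converges. Chen, Ho and Issa~\cite{CHI} identified the limit as a minimum, over the empirical measure of the spins, of an entropy plus a solution of the same equation with a constrained initial condition. Boursier and Mourrat~\cite{BM} obtained a formula of this kind for Ising spins with external fields. The general case of~\eqref{e.conj} is stated as an open problem in \cite[Conjecture~1.2]{CHI}.

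The characteristics of~\eqref{e.hj} are encoded by the functional
\[
\J_{t,q}(q',p)=\psi(q')+\la q-q',p\ra+t\bxi(p),
\]
where $\la\cdot,\cdot\ra$ is the inner product of $L^2$. Write $V(p)=\nabla\xi\circ p$. A \emph{critical point} of $\J_{t,q}$ is a pair satisfying
\begin{equation}\label{e.crit}
q'=q+tV(p),\qquad p=\nabla\psi(q').
\end{equation}
It corresponds to a straight characteristic joining $(0,q')$ to $(t,q)$. The associated \emph{critical value} is
\begin{equation}\label{e.theta}
\J_{t,q}(q',p)=\psi(q')-t\theta(p),\qquad\text{where }\theta(p)=\la p,V(p)\ra-\bxi(p).
\end{equation}
By \cite{CM} and \cite{Ho}, the limit free energy is always a critical value.

\subsection{Envelope representation and martingale characteristics}\label{s.informal}

For the viscosity solution, Chen~\cite{Chen} proved an averaged statement, extending a finite-dimensional theorem of Evans~\cite{Evans14}. If $\nabla\psi$ is Lipschitz, then for each $(t,q)$ there is a probability measure $\gamma$ on $\Q_2$ such that
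\begin{equation}\label{e.chen}
f(t,q)=\int\J_{t,q}(q',\nabla\psi(q'))\dd\gamma(q').
\end{equation}
Two matters are left open in~\cite{Chen}. The first is whether, at a point of differentiability, one can also have
\begin{equation}\label{e.open}
\partial_tf(t,q)=\int\bxi(\nabla\psi)\dd\gamma,\qquad\nabla f(t,q)=\int\nabla\psi\dd\gamma.
\end{equation}
These identities are obtained there only for limits of derivatives of finite-dimensional approximations of $f$. The second is to understand when $\gamma$ is unique and when it is a Dirac mass.

Formula~\eqref{e.chen} does not relate the points $q'$ to characteristics through $(t,q)$. Our first result supplies this relation.

\begin{result}[Martingale characteristics]\label{r.1}
For every $(t,q)$, there is a random path $(P_s)_{0\le s\le1}$ in $\Q_2$ such that $P_s$ and $\bxi(P_s)$ are both martingales and, almost surely,
\begin{equation}\label{e.pathwise}
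X_1=q+t\int_0^1V(P_s)\dd s,\qquad P_1=\nabla\psi(X_1),\qquad f(t,q)=\psi(X_1)-t\int_0^1\theta(P_s)\dd s.
\end{equation}
The mean of $(\bxi(P_s),P_s)$ can be prescribed to be any generalized gradient of $f$ at $(t,q)$.
\end{result}

If $P$ is constant in time, then~\eqref{e.pathwise} reduces to~\eqref{e.crit} and~\eqref{e.theta}. The precise statement is Theorem~\ref{t.main}. It does not require $\psi$ to be differentiable, and it also gives the value of $f$ at intermediate times. For quadratic $\xi$ it has a converse, Theorem~\ref{t.converse}: no other Lipschitz function has this representation. Taking expectations in~\eqref{e.pathwise} answers the first question above.

\begin{result}[Envelope representation of the derivatives]\label{r.2}
At every point where $f$ is Gateaux differentiable, \eqref{e.chen} and~\eqref{e.open} hold with one and the same measure $\gamma$. Its support lies in an explicit compact set of paths at $L^\infty$-distance $O(t)$ from $q$.
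\end{result}

This is part of Theorem~\ref{t.envelope}, which contains Theorems~2.5 and~2.9 of~\cite{Chen}. As for the second question, our measure is unique and a Dirac mass for small $t$, and also at points of differentiability when $\xi$ is strictly convex (Proposition~\ref{p.dirac}). In general it need not be a Dirac mass, even when $\psi$ comes from a spin glass.

\begin{result}[A spin glass for which averaging is necessary]\label{r.3}
There is a model with $D=2$, with quadratic $\xi$, and with $\mu$ supported on four points, such that $f(t,q)$ is not a critical value of $\J_{t,q}$ for $(t,q)$ in a nonempty open set. For this model, the conjecture~\eqref{e.conj} is false.
\end{result}

The dimension $D=2$ is the smallest possible, since~\eqref{e.conj} holds for convex $\xi$. The example does not decide~\eqref{e.conj} for multi-species models with $\pm1$ spins and external fields.

We comment on the proofs. Result~\ref{r.1} starts from the fact that the gradient of a viscous approximation is a martingale along a suitable diffusion. This is the probabilistic form of the adjoint method used in \cite{Evans10,Evans14,Chen}. We keep the whole martingale in the limit, rather than only the law of the endpoint. The obstacle to~\eqref{e.open} identified in~\cite{Chen} is the approximation of derivatives of $f$ by finite-dimensional ones, on a cone with empty interior. We avoid it by convexity. The means of all martingale characteristics form a compact convex set, so it is enough to approximate one difference quotient in one direction at a time.

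In Result~\ref{r.3}, the free energy is essentially a minimum over the densities of two rare spin values. The comparison principle allows the viscosity solution to change these densities, by a jump of mean zero, halfway through the time interval. For a suitable non-convex $\xi$, this gives a strictly smaller value than any fixed choice.

\subsection{Other related works}\label{s.related}

Generalized characteristics go back to Dafermos~\cite{Dafermos} for conservation laws. Our generalized gradient is that of Clarke~\cite{Clarke}, adapted to a cone. The compactness of bounded martingales that we use is an elementary case of the criterion of Meyer and Zheng~\cite{MZ}.

In finite dimensions, viscosity solutions of non-convex equations are known to differ in general from solutions selected among characteristics; see \cite{Bernard,Wei,Roos}. Roos~\cite{Roos} showed that this happens, for some smooth initial condition, for every integrable Hamiltonian that is neither convex nor concave. Her example for a saddle Hamiltonian, built from a minimum of two functions, guided ours. The new difficulty is that $\psi$ must come from a spin distribution. Solutions obtained by translation, like those in Lemma~\ref{l.upper}, also underlie the formula of~\cite{CMperc}. The mean-zero jump resembles the splitting used in games with incomplete information~\cite{CR}.

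\subsection{Outline}\label{s.outline}

Section~\ref{s.def} contains the definitions and the precise statements. Section~\ref{s.approx} constructs approximate martingale characteristics and proves their compactness. Section~\ref{s.example} proves three estimates for the model of Result~\ref{r.3}, and can be read independently of Section~\ref{s.approx}. The theorems are proved in Section~\ref{s.proofs}.

\section{Definitions and main results}\label{s.def}

We write $L^r=L^r([0,1);\Sym^D)$, and identify matrices with constant paths. Norms of paths are taken in $L^2$ unless indicated otherwise. Set
\[
\Z=[0,\infty)\times\Q_2,\qquad\K=\{p\in\Q:|p|_{L^\infty}\le1\},\qquad\Q_2^*=\{v\in L^2:\la v,q\ra\ge0\ \forall q\in\Q_2\}.
\]
A function $g$ is \emph{$\Q_2^*$-increasing} if $g(q')\ge g(q)$ whenever $q'-q\in\Q_2^*$.

Let $\cL^j\subset L^2$ be the space of paths that are constant on dyadic intervals of length $2^{-j}$. Let $\pi_j$ be the orthogonal projection onto $\cL^j$, and write $\pi_j(t,q)=(t,\pi_jq)$. We put
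\[
\Q^j=\Q_2\cap\cL^j=\pi_j\Q_2,\qquad\K^j=\K\cap\cL^j=\pi_j\K,\qquad\Z^j=(0,\infty)\times\itr\Q^j.
\]
The interior is taken in $\cL^j$, and is nonempty. Gradients and Laplacians on $\cL^j$ refer to the inner product of $L^2$.

\subsection{Differentiability and viscosity solutions}

In the next definition, $G$ is either $\Q_2$ or $\Z$, with ambient Hilbert space $L^2$ or $\R\times L^2$. A \emph{dyadic direction} is an element of $\bigcup_j\cL^j$ or of $\R\times\bigcup_j\cL^j$, respectively. Dyadic directions are dense, and each of them is a difference $v_+-v_-$ of two elements of $G$.

\begin{definition}[Derivatives]
Let $g:G\to\R$ be Lipschitz and let $z\in G$. We say that $g$ is \textbf{Gateaux differentiable} at $z$, with derivative $\zeta$, if
\[
g(z+hv)=g(z)+h\la\zeta,v\ra+o(h)\quad\text{as }h\downarrow0,\qquad\text{for every }v\in G.
\]
For a dyadic direction $v$, set
\[
g^\circ(z;v)=\limsup_{\substack{z'\to z,\ h\downarrow0\\ z',\,z'+hv\in G}}\frac{g(z'+hv)-g(z')}h.
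\]
The \textbf{generalized gradient} $\partial g(z)$ is the set of $\zeta$ such that $\la\zeta,v\ra\le g^\circ(z;v)$ for all dyadic directions $v$.
\end{definition}

The function $g^\circ(\cdot\,;v)$ is upper semicontinuous, by a diagonal argument. Choosing $z'=z+hv_-$ shows that a Gateaux derivative belongs to $\partial g(z)$. If $g$ is continuously differentiable, the mean value theorem gives $\partial g(z)=\{\nabla g(z)\}$. Our notion of Gateaux differentiability is implied by Fr\'echet differentiability relative to $G$, and also by the notion in~\cite{CM}, which holds on a dense set \cite[Proposition~2.7]{CM}.

We assume throughout:
\begin{enumerate}
\item[(A)] The function $\psi:\Q_2\to\R$ is $\Q_2^*$-increasing, and $|\psi(q)-\psi(q')|\le|q-q'|_{L^1}$.
\item[(B)] The function $\xi$ is smooth. For all $a,b\in\Sym^D_+$, both $\nabla\xi(a)$ and $\nabla\xi(a+b)-\nabla\xi(a)$ belong to $\Sym^D_+$.
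\end{enumerate}
The hypotheses of~\cite{Chen} are (B) and the following condition, which implies (A):
\begin{enumerate}
\item[(A$^+$)] The function $\psi$ is Fr\'echet differentiable relative to $\Q_2$, and $\nabla\psi$ is a Lipschitz map from $\Q_2$ to $\K$.
\end{enumerate}
By (B), the map $V$ is Lipschitz from $\K$ to $\Q_2$, and sends $\K^j$ into $\Q^j$. We let $\W\subset\Q_2$ be the closed convex hull of $V(\K)$. It is contained in a multiple of $\K$, and both sets are compact in $L^2$ by~\eqref{e.omega} below.

In~\cite{CX}, equation~\eqref{e.hj} is interpreted by replacing $\bxi$ with a Lipschitz and $\Q_2^*$-increasing function $\sH:L^2\to\R$ that equals $\bxi$ on $\K$. We denote by $f$ the resulting Lipschitz viscosity solution, which does not depend on this regularization. We only need the following facts about it. They come from \cite[Proposition~3.1]{CXcones} and \cite[Theorem~4.7]{CX}; see also \cite[Lemmas~2.8 and~3.10]{Chen}.

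\begin{proposition}[Chen--Xia]\label{p.CX}
For each $j\in\N$, consider the finite-dimensional equation
\begin{equation}\label{e.hjj}
\partial_tg-\sH(\nabla g)=0\qquad\text{on }\Z^j,
\end{equation}
with no boundary condition.
\begin{enumerate}
\item If a Lipschitz viscosity subsolution of~\eqref{e.hjj} lies below a Lipschitz viscosity supersolution at time zero, then it does so at all times.
\item Equation~\eqref{e.hjj} has a unique Lipschitz viscosity solution $f_j$ with $f_j(0,\cdot)=\psi$. After extending $f_j$ by continuity to $[0,\infty)\times\Q^j$, we have $f_j\circ\pi_j\to f$ uniformly on bounded subsets of $\Z$.
\end{enumerate}
\end{proposition}

\subsection{Precise statements of Results~\ref{r.1} and~\ref{r.2}}

Let $P=(P_s)_{0\le s\le1}$ be a c\`adl\`ag martingale with values in $\K$, on some probability space with a filtration $(\F_s)$. The initial value $P_0$ may be random. We call $(\E\bxi(P_1),\E P_1)$ the \emph{slope} of $P$. Given $(t,q)\in\Z$, we associate with $P$ the curve
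\begin{equation}\label{e.X}
X_s=q+t\int_0^sV(P_r)\dd r\in\Q_2.
\end{equation}

\begin{definition}[Martingale characteristic]
Let $g:\Z\to\R$ be Lipschitz with $g(0,\cdot)=\psi$. We call $P$ a \textbf{martingale characteristic} of $g$ from $(t,q)$ if:
\begin{enumerate}
\item[(M1)] $(\bxi(P_s))_{0\le s\le1}$ is also a martingale;
\item[(M2)] almost surely, $P_1\in\partial\psi(X_1)$;
\item[(M3)] almost surely, $g((1-s)t,X_s)=g(t,q)+t\int_0^s\theta(P_r)\dd r$ for all $s\in[0,1]$.
\end{enumerate}
\end{definition}

\begin{theorem}[Martingale characteristics]\label{t.main}
Assume \textup{(A)} and \textup{(B)}, and let $z\in\Z$. The set $\partial f(z)$ is nonempty, and each of its elements is the slope of a martingale characteristic of $f$ from $z$.

The same is true of every subsequential limit of $(\partial_t,\nabla)f_j(z_j)$, where $z_j\in\Z^j$ are points of differentiability of $f_j$ converging to $z$.
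\end{theorem}

\begin{theorem}[Envelope representation]\label{t.envelope}
Assume \textup{(A)} and \textup{(B)}. Let $P$ be a martingale characteristic of $f$ from $(t,q)$ with slope $(a,p)$, and let $\gamma$ be the law of $(X_1,P_1)$. Then $\gamma$ is supported in the compact set $\{(q',p')\in(q+t\W)\times\K:p'\in\partial\psi(q')\}$, and
\begin{equation}\label{e.envelope}
f(t,q)=\int\J_{t,q}(q',p')\dd\gamma,\qquad a=\int\bxi(p')\dd\gamma,\qquad p=\int p'\dd\gamma.
\end{equation}
If $\xi$ is a quadratic form, then also
\begin{equation}\label{e.bary}
q=\int\big(q'-tV(p')\big)\dd\gamma.
\end{equation}
If $f$ is Gateaux differentiable at $(t,q)$, then one can take $(a,p)=(\partial_tf,\nabla f)(t,q)$, and in this case $a=\bxi(p)$.
\end{theorem}

Under (A$^+$) we have $p'=\nabla\psi(q')$ on the support of $\gamma$, so~\eqref{e.envelope} gives~\eqref{e.chen} and~\eqref{e.open}.

\begin{theorem}[Converse]\label{t.converse}
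Assume \textup{(A)} and \textup{(B)}, and let $\xi$ be a quadratic form. Let $g:\Z\to\R$ be Lipschitz with $g(0,\cdot)=\psi$. Suppose that, for every $z\in\Z$, each element of $\partial g(z)$ is the slope of a martingale characteristic of $g$ from $z$. Then $g=f$.
\end{theorem}

\subsection{Precise statement of Result~\ref{r.3}}

We first record the cases in which the measure is trivial. A martingale characteristic is \emph{classical} if it is deterministic, and hence constant in time.

\begin{proposition}[Dirac masses and uniqueness]\label{p.dirac}
Assume \textup{(A$^+$)} and \textup{(B)}, and consider martingale characteristics of $f$ from $(t,q)$.
\begin{enumerate}
\item The measure $\gamma$ is a Dirac mass if and only if $P$ is classical. If $P$ is constant in time with positive probability, then $f(t,q)$ is a critical value of $\J_{t,q}$.
\item If $t\,\mathrm{Lip}(\nabla\psi)\,\mathrm{Lip}(V|_\K)<1$, there is exactly one martingale characteristic, and it is classical.
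\item If $\xi$ is strictly convex on $\Sym^D_+$, every martingale characteristic is almost surely constant in time. If, in addition, $f$ has a Gateaux derivative at $(t,q)$, the only martingale characteristic with this slope is $P\equiv\nabla f(t,q)$.
\end{enumerate}
\end{proposition}

For the example, we take $D=2$ and
\begin{equation}\label{e.model}
H_N(\sigma)=\frac1{\sqrt{2N}}\sum_{i,k=1}^N(g_{ik}+g_{ki})\sigma_{1i}\sigma_{2k},\qquad\xi(a)=a_{11}a_{22}+a_{12}a_{21},
\end{equation}
where the $g_{ik}$ are independent standard Gaussians. This is a two-layer model with a symmetric coupling matrix. On $\Sym^2$, the map $\nabla\xi$ exchanges the two diagonal entries, so (B) holds.

\begin{theorem}[Counterexample]\label{t.example}
For the model~\eqref{e.model}, there is a probability measure $\mu$ on four points of the unit ball of $\R^2$ such that the following holds with $\psi=F_1(0,\cdot)$.
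\begin{enumerate}
\item There is $t>0$ such that $\inf_{N\ge1}F_N(t,0)>f(t,0)$.
\item For all $(t,q)$ in a nonempty relatively open subset of $\Z$, every critical value of $\J_{t,q}$ is strictly larger than $f(t,q)$. At these points, every martingale characteristic of $f$ is almost surely non-constant, and no Dirac mass on the graph of $\nabla\psi$ satisfies both~\eqref{e.envelope} and~\eqref{e.bary}.
\end{enumerate}
\end{theorem}

\section{Analysis of approximations}\label{s.approx}

\subsection{Basics}

Let $p\in\K$. Since $|a|\le\tr a$ on $\Sym^D_+$, the oscillation of $p$ on an interval is at most that of $\tr p$. The latter function is increasing, with values in $[0,\sqrt D]$. Summing over dyadic intervals gives
\begin{equation}\label{e.omega}
|p-\pi_jp|\le\omega_j:=(D2^{-j})^{1/2}\qquad\text{for all }p\in\K.
\end{equation}
Thus the closed convex set $\K$ is compact, and so is $\W$.

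The next lemma moves difference quotients into the interiors of finite-dimensional cones.

\begin{lemma}[Interior segments]\label{l.segments}
Let $g$ be Lipschitz on $\Z$. Let $g_j$ be continuous functions on $[0,\infty)\times\Q^j$ such that $g_j\circ\pi_j\to g$ pointwise. For each $z\in\Z$ and each dyadic direction $v$, there are sequences satisfying
\begin{equation}\label{e.segments}
j_n\to\infty,\qquad h_n\downarrow0,\qquad z_n\to z,\qquad[z_n,z_n+h_nv]\subset\Z^{j_n},
\end{equation}
along which $h_n^{-1}\big(g_{j_n}(z_n+h_nv)-g_{j_n}(z_n)\big)\to g^\circ(z;v)$.
\end{lemma}

\begin{proof}
Take $z_n'$ and $h_n$ realizing the upper limit in the definition of $g^\circ(z;v)$. For large $j$ we have $\pi_jv=v$, so $\pi_jz_n'$ and $\pi_jz_n'+h_nv$ lie in $[0,\infty)\times\Q^j$. Choose $j_n\ge n$ so large that replacing $(g,z_n')$ by $(g_{j_n},\pi_{j_n}z_n')$ changes the base point and the quotient by at most $1/n$. Then add to $\pi_{j_n}z_n'$ a sufficiently small element of $\Z^{j_n}$.
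\end{proof}

\begin{lemma}\label{l.max}
Let $g$ be Lipschitz on $\Z$ and let $z\in\Z$. The set $\partial g(z)$ is nonempty, convex and weakly compact. For each dyadic direction $v$, we have $g^\circ(z;v)=\max_{\zeta\in\partial g(z)}\la\zeta,v\ra$.
\end{lemma}

\begin{proof}
The set is closed, convex, and bounded by the Lipschitz constant of $g$. Apply Lemma~\ref{l.segments} with $g_j$ the restriction of $g$. By the theorems of Rademacher and Fubini, after an arbitrarily small translation, $g_{j_n}$ is differentiable at almost every point of the $n$-th segment. At one such point $\tilde z_n$, its gradient $\zeta_n$ satisfies $\la\zeta_n,v\ra\ge g^\circ(z;v)-o(1)$. Also $\la\zeta_n,w\ra\le g^\circ(\tilde z_n;w)$ for all $w\in\R\times\cL^{j_n}$. By upper semicontinuity, a weak limit point $\zeta$ of $(\zeta_n)$ lies in $\partial g(z)$, and $\la\zeta,v\ra=g^\circ(z;v)$.
\end{proof}

We now quantify how far a martingale is from being a characteristic of $f$. Let
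\[
\Lambda_j=\{(x,p)\in\Q_2\times\K:\la p,v\ra\le\psi^\circ(x;v)\text{ for all }v\in\cL^j\}.
\]
These sets are closed, and they decrease to $\Lambda_\infty=\{(x,p)\in\Q_2\times\K:p\in\partial\psi(x)\}$. Put $f_\infty=f$ and $\pi_\infty=\mathrm{id}$. For $j\in\N\cup\{\infty\}$, $z=(t,q)\in\Z$, and a c\`adl\`ag martingale $P$ in $\K$, define
\begin{align*}
\err_j(z,P)={}&\int_0^1\E\big|\E[\bxi(P_1)\mid\F_s]-\bxi(P_s)\big|\dd s+\E\big[1\wedge\dist((X_1,P_1),\Lambda_j)\big]\\
&+\sup_{0\le s\le1}\E\Big|f_j((1-s)t,\pi_jX_s)-f_j(\pi_jz)-t\int_0^s\theta(P_r)\dd r\Big|.
\end{align*}
A martingale characteristic of $f$ from $z$ satisfies $\err_\infty(z,P)=0$.

\subsection{Finite-dimensional PDEs}

In this subsection $j\in\N$ is fixed, and $C_j$ denotes constants that may depend on it. We first extend the initial condition to $\cL^j$, keeping its gradient in $\K^j$.

\begin{lemma}[Extension]\label{l.extension}
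There is a Lipschitz function $\bar\psi:\cL^j\to\R$ that equals $\psi$ on $\Q^j$ and satisfies $\nabla\bar\psi\in\K^j$ almost everywhere.
\end{lemma}

\begin{proof}
Let $p$ be the gradient of $\psi|_{\Q^j}$ at an interior point of differentiability. By (A), we have $|p|_{L^\infty}\le1$, and $\la p,v\ra\ge0$ for $v\in\cL^j\cap\Q_2^*$. This last set is the dual cone of $\Q^j$ in $\cL^j$, because $\pi_j\Q_2=\Q^j$. Hence $p\in\K^j$.

Let $k(v)=\max_{p\in\K^j}\la p,v\ra$. Integrating along almost every segment and using continuity, we get $\psi(x)-\psi(y)\le k(x-y)$ on $\Q^j$. Therefore
\[
\bar\psi(x)=\inf_{y\in\Q^j}\{\psi(y)+k(x-y)\}
\]
equals $\psi$ on $\Q^j$. Since $k$ is subadditive, $\bar\psi(x)\le\bar\psi(x')+k(x-x')$ for all $x,x'\in\cL^j$. So $\bar\psi$ is finite and Lipschitz, and its gradient lies in $\K^j$ wherever it exists.
\end{proof}

For $\nu\in(0,1)$, let $\psi_\nu$ be the convolution of $\bar\psi$ with a standard mollifier supported in the ball of radius $\sqrt\nu$. Then $\nabla\psi_\nu\in\K^j$ and $\nu|\Delta\psi_\nu|\le C_j\sqrt\nu$. Choose $\mathsf G\in C_c^\infty(\cL^j)$ equal to $\bxi$ near $\K^j$, so that $\nabla\mathsf G=V$ on $\K^j$. Let $f_{j,\nu}$ solve
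\begin{equation}\label{e.viscous}
\partial_tf_{j,\nu}=\mathsf G(\nabla f_{j,\nu})+\nu\Delta f_{j,\nu}\quad\text{on }(0,\infty)\times\cL^j,\qquad f_{j,\nu}(0,\cdot)=\psi_\nu.
\end{equation}
By standard parabolic theory, $f_{j,\nu}$ is smooth, and its derivatives of positive order are bounded on bounded time intervals.

\begin{lemma}[Viscous approximations]\label{l.viscous}
We have $\nabla f_{j,\nu}\in\K^j$ everywhere, and $f_{j,\nu}\to f_j$ locally uniformly on $[0,\infty)\times\Q^j$ as $\nu\to0$. Moreover, for each $z\in\Z^j$ there is a continuous martingale $P^{z,\nu}$ in $\K^j$ such that
\[
\err_j(z,P^{z,\nu})+\big|(\partial_t,\nabla)f_{j,\nu}(z)-\big(\E\bxi(P_1^{z,\nu}),\E P_1^{z,\nu}\big)\big|\longrightarrow0
\]
as $\nu\to0$, uniformly for $z$ in compact subsets of $\Z^j$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We construct the martingale. Write $g=f_{j,\nu}$, and let $z=(t,x)\in(0,\infty)\times\cL^j$. Let $B$ be a standard Brownian motion in $\cL^j$, and solve
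\[
\mathrm dY_s=t\,\nabla\mathsf G\big(\nabla g((1-s)t,Y_s)\big)\dd s+\sqrt{2\nu t}\dd B_s,\qquad Y_0=x.
\]
Set $\mathcal Aw=\partial_tw-\la\nabla\mathsf G(\nabla g),\nabla w\ra-\nu\Delta w$. For smooth $w$, It\^o's formula reads
\begin{equation}\label{e.ito}
\mathrm d\big[w((1-s)t,Y_s)\big]=-t\,\mathcal Aw\dd s+\sqrt{2\nu t}\,\la\nabla w,\mathrm dB_s\ra.
\end{equation}
Differentiating~\eqref{e.viscous} shows that $\mathcal A$ annihilates every first derivative of $g$. Hence
\[
(A_s,P_s)=(\partial_tg,\nabla g)((1-s)t,Y_s)
\]
is a bounded martingale. At the final time,
\begin{equation}\label{e.terminal}
P_1=\nabla\psi_\nu(Y_1)\in\K^j,\qquad|A_1-\bxi(P_1)|\le C_j\sqrt\nu.
\end{equation}
Taking expectations shows that $(\partial_t,\nabla)g(z)$ is within $C_j\sqrt\nu$ of the slope of $P$, and that $\nabla g(z)\in\K^j$. We take $P^{z,\nu}=P$.

\textbf{Step 2.} We identify the limit of $f_{j,\nu}$. Since $z$ was arbitrary, the functions $f_{j,\nu}$ are Lipschitz uniformly in $\nu$, and they solve~\eqref{e.viscous} with $\sH$ in place of $\mathsf G$. By stability of viscosity solutions, each locally uniform limit point as $\nu\to0$ solves~\eqref{e.hjj}, with initial condition $\psi$ on $\Q^j$. By Proposition~\ref{p.CX}, it equals $f_j$ on $[0,\infty)\times\Q^j$.

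\textbf{Step 3.} We bound the three terms of $\err_j(z,P)$, for $z$ in a compact set $Z\subset\Z^j$. By~\eqref{e.ito} and It\^o's isometry,
\[
2\nu t\,\E\int_0^1|\nabla^2g|^2((1-s)t,Y_s)\dd s=\E|P_1-P_0|^2\le1.
\]
We have $A_s-\bxi(P_s)=\nu\Delta g((1-s)t,Y_s)$ and $A_s=\E[A_1\mid\F_s]$. With~\eqref{e.terminal}, this bounds the first term by $C_j\sqrt\nu(1+t^{-1/2})$.

Next, $\mathcal Ag=-\theta(\nabla g)$, so~\eqref{e.ito} gives
\[
\E\Big|g((1-s)t,Y_s)-g(z)-t\int_0^s\theta(P_r)\dd r\Big|\le\sqrt{2\nu t}.
\]
The curve~\eqref{e.X} is $X_s=Y_s-\sqrt{2\nu t}B_s$, and it stays in a fixed compact subset of $\Q^j$. As $|\nabla g|\le1$, Step~2 shows that the third term tends to zero.

For the second term, note that $X_1$ lies in
\[
Z'=\{x+tw:(t,x)\in Z,\ w\in\W\cap\cL^j\},
\]
which is a compact subset of $\itr\Q^j$. The probability that $|Y_1-X_1|>\nu^{1/4}$ tends to zero. By compactness, it therefore suffices to show the following: if $\nu_n\to0$, $y_n\to x'\in Z'$ and $\nabla\psi_{\nu_n}(y_n)\to p$, then $(x',p)\in\Lambda_j$. For large $n$, the vector $\nabla\psi_{\nu_n}(y_n)$ is an average of gradients $\nabla\bar\psi(y)$ at points $y\in\itr\Q^j$ at distance $o(1)$ from $x'$. Each of them satisfies $\la\nabla\bar\psi(y),v\ra\le\psi^\circ(y;v)$ for $v\in\cL^j$. The upper semicontinuity of $\psi^\circ(\cdot\,;v)$ gives the claim.
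\end{proof}

The following estimate will show that $f$ satisfies the equation wherever it is Gateaux differentiable.

\begin{lemma}[Comparison with affine solutions]\label{l.affine}
For $(t,q)\in\Z$, $h>0$ and $p\in\K$,
\[
|f(t+h,q)-f(t,q)-h\bxi(p)|\le\sup_{w\in\W}|f(t,q+hw)-f(t,q)-h\la p,w\ra|.
\]
\end{lemma}

\begin{proof}
The function $g(s,y)=f_{j,\nu}(t+s,y)-\la p,y\ra-s\bxi(\pi_jp)$ on $[0,\infty)\times\cL^j$ solves $\partial_sg=\la b,\nabla g\ra+\nu\Delta g$, where
\[
b(s,y)=\int_0^1V\big((1-\lambda)\pi_jp+\lambda\nabla f_{j,\nu}(t+s,y)\big)\dd\lambda\in\W\cap\cL^j.
\]
By It\^o's formula and the convexity of $\W$, we have $g(h,x)=\E g(0,x+hW+\sqrt{2\nu}B_h)$ for some random $W\in\W\cap\cL^j$. Thus
\[
|g(h,x)-g(0,x)|\le\sup_{w\in\W\cap\cL^j}|g(0,x+hw)-g(0,x)|+C_j\sqrt{\nu h}.
\]
Take $x=\pi_jq$, and let $\nu\to0$ and then $j\to\infty$.
\end{proof}

\subsection{Compactness of martingales}

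\begin{lemma}\label{l.compact}
Let $z_n\to z$ in $\Z$, and let $j_n\in\N\cup\{\infty\}$ tend to infinity. Let $P^n$ be c\`adl\`ag martingales in $\K$ with $\err_{j_n}(z_n,P^n)\to0$. Then, along a subsequence, the slopes of $P^n$ converge to the slope of a martingale characteristic of $f$ from $z$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We construct the limit. Let $\mathbb D$ be the set of dyadic rationals in $[0,1]$. The space $\K^{\mathbb D}$ is compact and metrizable. Along a subsequence, $(P^n_r)_{r\in\mathbb D}$ therefore converges in law to some $(\tilde P_r)_{r\in\mathbb D}$. The limit is a martingale in its own filtration $(\tilde\F_r)$. Set $P_1=\tilde P_1$, $\F_1=\tilde\F_1$ and, for $s<1$,
\[
P_s=\lim_{r\in\mathbb D,\ r>s,\ r\to s}\tilde P_r,\qquad\F_s=\bigcap_{r\in\mathbb D,\ r>s}\tilde\F_r.
\]
We apply Doob's regularization theorem to countably many coordinates, and use that weak and strong convergence agree on $\K$. It follows that $P$ is a well-defined c\`adl\`ag martingale in $\K$. Its slope is the limit of the slopes of $P^n$.

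\textbf{Step 2.} We show that time integrals converge. Write $r_k=2^{-k}\lceil2^kr\rceil$. By orthogonality of martingale increments,
\begin{equation}\label{e.riemann}
\E\int_0^1|P^n_r-P^n_{r_k}|^2\dd r\le2^{-k}\sum_{i=1}^{2^k}\E\big|P^n_{i2^{-k}}-P^n_{(i-1)2^{-k}}\big|^2\le2^{-k}.
\end{equation}
Let $\Phi$ be one of the Lipschitz maps $V$, $\theta$, $\bxi$ on $\K$. The Riemann sum $\int_0^s\Phi(P^n_{r_k})\dd r$ is a continuous function of $(P^n_r)_{r\in\mathbb D}$. By~\eqref{e.riemann}, it approximates $\int_0^s\Phi(P^n_r)\dd r$ in mean square, uniformly in $n$. Also, $\int_0^s\Phi(\tilde P_{r_k})\dd r\to\int_0^s\Phi(P_r)\dd r$ almost surely, by dominated convergence. Consequently, $(P^n_r)_{r\in\mathbb D}$ and any finite family of the integrals $\int_0^s\Phi(P^n_r)\dd r$ converge jointly in law to $\tilde P$ and the corresponding integrals of $P$.

\textbf{Step 3.} We check the three conditions. By Step~2 and Proposition~\ref{p.CX}, the identity in (M3) holds almost surely for each fixed $s$. Both sides are continuous in $s$, so (M3) follows.

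For fixed $j\in\N$, we have $\Lambda_{j_n}\subset\Lambda_j$ for large $n$. Hence $(X_1,P_1)\in\Lambda_j$ almost surely for every $j$, which is (M2).

Finally, take $r<r'$ in $\mathbb D$, and let $\Psi$ be a continuous function on $\K^{\mathbb D}$ depending only on the coordinates up to time $r$. Then
\[
\bigg|\E\Big[\Psi(P^n)\Big(\bxi(P^n_1)-\frac1{r'-r}\int_r^{r'}\bxi(P^n_{s'})\dd s'\Big)\Big]\bigg|\le\frac{\sup|\Psi|}{r'-r}\,\err_{j_n}(z_n,P^n).
\]
In the limit, $\bxi(P_1)-\frac1{r'-r}\int_r^{r'}\bxi(P_{s'})\dd s'$ has conditional mean zero given $\tilde\F_r$, and hence given $\F_s$ for any $s<r$. Let $r,r'\downarrow s$. Right-continuity gives $\E[\bxi(P_1)\mid\F_s]=\bxi(P_s)$, which is (M1).
\end{proof}

\begin{remark}
The compactness of $\K$ replaces the moment criterion in \cite[Lemma~3.18]{Chen}. Some such input is needed, since bounded moments alone do not give tightness in $L^2$: consider the Dirac masses at the paths $2^{j/2}\one_{[1-2^{-j},1)}I_D$.
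\end{remark}

\section{Analysis of the example}\label{s.example}

\subsection{The model}

We recall the definition of the initial condition. Let $\mathfrak R$ be the Ruelle cascade with uniformly distributed overlap $\alpha\wedge\alpha'$. For bounded $q\in\Q$, let $w^q$ be, conditionally on $\mathfrak R$, a centered Gaussian process with $\E[w^q(\alpha)w^q(\alpha')^\intercal]=q(\alpha\wedge\alpha')$. With $q(1)=\lim_{u\uparrow1}q(u)$, the function $F_1(0,\cdot)$ is
\[
\psi_\mu(q)=-\E\log\iint\exp\big(\sqrt2\,w^q(\alpha)\cdot\sigma-q(1)\cdot\sigma\sigma^\intercal\big)\dd\mu(\sigma)\dd\mathfrak R(\alpha).
\]
We write $\la\cdot\ra$, with a single argument, for the associated Gibbs average, and $(\sigma',\alpha')$ for a second replica. The following facts hold in every dimension. See \cite[Section~4, Proposition~5.1 and Corollary~5.2]{CM}, and also \cite[Lemma~2.1]{CHI}.
\begin{enumerate}
\item[(S1)] If $\mu$ is supported in the unit ball, $\psi_\mu$ extends to a function satisfying (A$^+$). For bounded $q\in\Q$ and $\kappa\in L^2$, we have $\la\kappa,\nabla\psi_\mu(q)\ra=\E\la\kappa(\alpha\wedge\alpha')\cdot\sigma\sigma'^\intercal\ra$.
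\item[(S2)] Under $\E\la\cdot\ra$, the overlap $\alpha\wedge\alpha'$ is uniform on $[0,1]$.
\end{enumerate}
In particular, $\psi_{\delta_v}(q)=\la vv^\intercal,q\ra$.

From now on, $\xi$ and $H_N$ are as in~\eqref{e.model}. For small $\eps>0$, set $v_1=(1,1)$, $v_2=(1,3)$, $\rho^2=\sqrt7\,\eps^2$, and
\[
\mu=\mu_0+e^{6/\eps}\delta_{v_1}+e^{10/\eps}\delta_{v_2},\qquad\mu_0=\tfrac12\big(\delta_{(0,\rho)}+\delta_{(0,-\rho)}\big).
\]
We write $\psi=\psi_\mu$ and $\psi_0=\psi_{\mu_0}$, and we put
\[
t_*=\eps^{-4},\qquad q_*=\eps^{-1/2}I_2.
\]
The \emph{type} $\tau$ of a spin is $i$ if it equals $v_i$, and $0$ otherwise.

This measure is not normalized, which is harmless. Dividing $\mu$ by its mass adds the same constant to $F_N$, $\psi$, $f$ and $\J$. Multiplying the spins by $\lambda$ replaces $F_N(t,q)$ by $F_N(\lambda^4t,\lambda^2q)$. Since $\xi$ is quadratic, this change of variables preserves~\eqref{e.hj} and its critical values. The measure in Theorem~\ref{t.example} is obtained by normalizing and taking $\lambda=1/4$. Below, $f$ and $f_j$ denote its solutions, expressed in the original variables.

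Let $\se=\mathrm{diag}(0,1)$. For $\ell\in[0,\infty)^2$, define
\[
S_\ell=\ell_1+\ell_2,\qquad U_\ell=3\ell_1+5\ell_2,\qquad M_\ell=\ell_1v_1v_1^\intercal+\ell_2v_2v_2^\intercal,\qquad Q_\ell=\xi(M_\ell).
\]
The number $\eps^3\ell_i$ will be the density of spins of type $i$. A direct computation gives, for $b\in\R$,
\begin{equation}\label{e.algebra}
Q_\ell=2\ell_1^2+16\ell_1\ell_2+18\ell_2^2=U_\ell^2-7S_\ell^2,\qquad\xi(M_\ell+b\,\se)=Q_\ell+S_\ell b.
\end{equation}
Note also that $Q_\ell\ge2S_\ell^2$ and $U_\ell\le5S_\ell$.

We have $\psi_0(q)=\chi(\rho^2q_{22})$, where $\chi$ is the initial condition for one centered $\pm1$ spin. By (S1), $\chi\ge\chi(0)=0$, and $\nabla\chi$ is Lipschitz with $\nabla\chi(0)=0$. For a constant path $y$,
\begin{equation}\label{e.phi}
\psi_0(y)=\varphi(\rho^2y_{22}),\qquad\varphi(x)=x-\E\log\cosh(\sqrt{2x}\,g)=x^2+O(x^3),
\end{equation}
where $g$ is a standard Gaussian. All asymptotic notation below refers to $\eps\to0$.

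\subsection{Upper bound on the viscosity solution}

\begin{lemma}\label{l.upper}
For $q\in\{0,q_*\}$, we have $f(t_*,q)\le-\big(1+\frac7{900}\big)\eps^2+o(\eps^2)$.
\end{lemma}

\begin{proof}
Discarding part of $\mu$ increases $\psi_\mu$. So $\psi(q)$ is at most each of
\[
\psi_0(q),\qquad\la v_1v_1^\intercal,q\ra-6/\eps,\qquad\la v_2v_2^\intercal,q\ra-10/\eps.
\]
For $\eps^3S_\ell\le1$, average these bounds with weights $1-\eps^3S_\ell$, $\eps^3\ell_1$ and $\eps^3\ell_2$. Since $\psi_0\ge0$, we get
\begin{equation}\label{e.initial}
\psi(q)\le\psi_0(q)+\eps^3\la M_\ell,q\ra-2\eps^2U_\ell\qquad\text{for all }q\in\Q_2.
\end{equation}

Let $\phi$ be a convex combination of translates $\psi_0(\cdot+c\,\se)$ with $c\ge0$. Its gradient has the form $b\,\se$, where $b$ is an increasing scalar path with $0\le b\le\rho^2$. Consider
\begin{equation}\label{e.explicit}
(t,q)\mapsto\phi(q+t\eps^3S_\ell\,\se)+\eps^3\la M_\ell,q\ra+t\eps^6Q_\ell.
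\end{equation}
Its time derivative is $\eps^3S_\ell\int_0^1b+\eps^6Q_\ell$. Its restriction to $\Z^j$ has spatial gradient $\eps^3M_\ell+(\pi_jb)\se$, which lies in $\K$ for fixed $\ell$ and small $\eps$. By~\eqref{e.algebra}, this restriction is a classical solution of~\eqref{e.hjj}, for every $j$.

Take $\ell^+=(\frac13,0)$, $\ell^-=(0,\frac15)$, and let $\ell^0$ be their midpoint. We abbreviate $S_{\ell^+}$ as $S^+$, and so on. All three points satisfy $U_\ell=1$, and
\[
(S^+,S^0,S^-)=\tfrac1{15}(5,4,3).
\]
Using~\eqref{e.initial} and Proposition~\ref{p.CX}, compare $f_j$ with the solutions~\eqref{e.explicit} for $\phi=\psi_0$ and $\ell=\ell^\pm$. Averaging the two bounds at time $t_*/2$ gives, on $\Q^j$,
\[
f_j\Big(\frac{t_*}2,q\Big)\le\frac12\sum_\pm\psi_0\Big(q+\frac{S^\pm}{2\eps}\se\Big)+\eps^3\la M^0,q\ra+\eps^2\Big(\frac{Q^++Q^-}4-2\Big).
\]
Up to a constant, the right-hand side is the initial value of~\eqref{e.explicit} for $\ell=\ell^0$ and a new $\phi$. We compare again for a time $t_*/2$, and let $j\to\infty$:
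\[
f(t_*,q)\le\frac12\sum_\pm\psi_0\Big(q+\frac{S^\pm+S^0}{2\eps}\se\Big)+\eps^3\la M^0,q\ra+\eps^2\Big(\frac{Q^++Q^-}4+\frac{Q^0}2-2\Big).
\]
Now take $q\in\{0,q_*\}$, and use~\eqref{e.phi} together with $Q_\ell=1-7S_\ell^2$. The right-hand side, divided by $\eps^2$, converges to
\[
-1+\frac7{225}\Big(\frac{(9/2)^2+(7/2)^2}2-\frac{25+9}4-\frac{16}2\Big)=-1-\frac7{900}.\qedhere
\]
\end{proof}

\subsection{Lower bound on the free energy}

\begin{lemma}\label{l.lower}
We have $\inf_{N\ge1}F_N(t_*,0)\ge-\eps^2-o(\eps^2)$.
\end{lemma}

\begin{proof}
Write the integral in~\eqref{e.FN} as $\sum_\tau Z_\tau$, where $\tau\in\{0,1,2\}^N$ lists the types of the spins. Fix $\tau$. Let $A=\{i:\tau_i\ne0\}$, and define $\ell$ by $\#\{i:\tau_i=k\}=N\eps^3\ell_k$ for $k=1,2$. Then $\sigma_{1i}=\one_A(i)$, and
\[
\sigma\sigma^\intercal/N=\eps^3M_\ell+(1-\eps^3S_\ell)\rho^2\se,\qquad H_N(\sigma)=H^\tau+\sum_{k\notin A}h_k\sigma_{2k}.
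\]
Here $H^\tau$ collects the terms of~\eqref{e.model} with $i,k\in A$, and $h_k=(2N)^{-1/2}\sum_{i\in A}(g_{ik}+g_{ki})$. These are independent centered Gaussians, with variances $N\eps^6Q_\ell$ and $\eps^3S_\ell$ respectively. Set $x=t_*\rho^2\eps^3S_\ell=\sqrt7\,\eps S_\ell$. By~\eqref{e.algebra},
\[
Z_\tau=\exp\big(\sqrt{2t_*}H^\tau+N\eps^2(2U_\ell-Q_\ell)\big)\prod_{k\notin A}e^{-x}\cosh(\sqrt{2t_*}\,\rho h_k).
\]

Fix $m\in(0,1/2)$, and let $\varphi_m(x)=x-\frac1m\log\E\cosh^m(\sqrt{2x}\,g)$. Jensen's inequality gives $\varphi_m\ge0$, and a Taylor expansion gives $\varphi_m(x)=(1-m)x^2+O(x^3)$. By independence,
\[
-\frac1{mN}\log\E Z_\tau^m=\eps^2\big((1-m)Q_\ell-2U_\ell\big)+(1-\eps^3S_\ell)\,\varphi_m(\sqrt7\,\eps S_\ell).
\]
We have $\E\log\sum_\tau Z_\tau\le\frac1m\log\sum_\tau\E Z_\tau^m$ and $\sum_\tau\eps^{3|A|}=(1+2\eps^3)^N$. Hence, for every $N$,
\begin{multline*}
F_N(t_*,0)\ge-\frac{2\eps^3}m+\inf_{\eps^3S_\ell\le1}\Big\{\eps^2\big((1-m)Q_\ell-2U_\ell\big)\\
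+(1-\eps^3S_\ell)\,\varphi_m(\sqrt7\,\eps S_\ell)-\frac{3\eps^3S_\ell}m\log\frac1\eps\Big\}.
\end{multline*}
If $S_\ell\ge11$, then $(1-m)Q_\ell-2U_\ell\ge S_\ell$, so the expression in braces is nonnegative for small $\eps$. If $S_\ell\le11$, then by~\eqref{e.algebra} it equals
\[
\eps^2\big((1-m)U_\ell^2-2U_\ell+o(1)\big)\ge-\eps^2\Big(\frac1{1-m}+o(1)\Big),
\]
uniformly in $\ell$. Since $m$ can be taken arbitrarily small, the lemma follows.
\end{proof}

Lemmas~\ref{l.upper} and~\ref{l.lower} already disprove~\eqref{e.conj}. The next estimate is needed only for the second part of Theorem~\ref{t.example}.

\subsection{Lower bound on the critical values}

\begin{lemma}\label{l.critical}
Uniformly over the critical points $(q',p)$ of $\J_{t_*,q_*}$, we have $\J_{t_*,q_*}(q',p)\ge-\eps^2-o(\eps^2)$.
\end{lemma}

\begin{proof}
The path $q'=q_*+t_*V(p)$ is bounded. Let $\la\cdot\ra$ be the Gibbs average at $q'$, and let $\tau,\tau'$ be the types of $\sigma,\sigma'$. For $i=1,2$, put
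\[
m_i=\la\one_{\tau=i}\ra,\qquad\ell_i=\eps^{-3}\E m_i,\qquad m=m_1+m_2.
\]
We drop the subscript $\ell$, and set $R=1+S$. The constants $C$ and the terms $o(1)$ below do not depend on the critical point.

\textbf{Step 1.} We show that two replicas rarely have different types. Since $q'-q_*\in\Q$, we may write $w^{q'}=\eps^{-1/4}g+w^{q'-q_*}$, where $g=(g_1,g_2)$ is an independent standard Gaussian vector. We have $m=\la\sigma_1\ra$, so
\[
\partial_{g_1}m=\sqrt2\,\eps^{-1/4}m(1-m),\qquad\partial_{g_2}m_2=\sqrt2\,\eps^{-1/4}\la\one_{\tau=2}(3-\sigma_2')\ra\ge\sqrt2\,\eps^{-1/4}m_2(1-m_2).
\]
Also $\la\one_{\tau\ne\tau'}\ra\le2m(1-m)+2m_2(1-m_2)$. We integrate by parts in $g$, and then split according to whether $|g|\le\log(1/\eps)$. This gives
\begin{equation}\label{e.types}
\E\la\one_{\tau\ne\tau'}\ra\le2\eps^{1/4}\,\E[|g|m]=o(1)\eps^3R.
\end{equation}

\textbf{Step 2.} We compute $p$. First, $\tau$ is independent of $\alpha\wedge\alpha'$ under $\E\la\cdot\ra$. To see this, apply (S1), after rescaling, to the enlarged spin $(\sigma,\one_{\tau=i},1)\in\R^4$ and to the path $q'$ padded with zeros. The Gibbs measure is unchanged. The gradient is an increasing path in $\Sym^4_+$, and its $(4,4)$ entry is constant by (S2). A positive semi-definite matrix with a zero diagonal entry vanishes on that row and column. So the $(3,4)$ entry is also constant, and it is the conditional probability of $\{\tau=i\}$ given $\alpha\wedge\alpha'$.

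Let $d(u)$ be the conditional probability of $\{\tau\ne\tau'\}$ given $\alpha\wedge\alpha'=u$. By independence, $d\le2\eps^3S$. Together with~\eqref{e.types}, this yields $|d|_{L^2}=o(1)\eps^3R$.

By (S1) and (S2), $p(u)$ is the conditional mean, given $\alpha\wedge\alpha'=u$, of
\[
\sigma\sigma'^\intercal=\sum_{i=1,2}\one_{\tau=i}\,v_iv_i^\intercal+\one_{\tau=\tau'=0}\,\sigma\sigma'^\intercal+O(\one_{\tau\ne\tau'}).
\]
The first term contributes $\eps^3M$, and the last contributes $O(d(u))$. For the middle term, let $\la\cdot\ra_0$ be the Gibbs average for $\mu_0$ at $q'$. For $\kappa\in L^2$,
\[
\E\la\one_{\tau=\tau'=0}\,\kappa(\alpha\wedge\alpha')\cdot\sigma\sigma'^\intercal\ra=\E\big[(1-m)^2\la\kappa(\alpha\wedge\alpha')\cdot\sigma\sigma'^\intercal\ra_0\big].
\]
By the Cauchy--Schwarz inequality and (S2), this differs from $\la\kappa,\nabla\psi_0(q')\ra$ by at most $2\rho^2(\E m)^{1/2}|\kappa|\le C\eps^{7/2}R|\kappa|$. Define the scalar path $b$ by $\nabla\psi_0(q')=\eps^3b\,\se$. We have shown that
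\[
p=\eps^3(M+b\,\se+r),\qquad|r|=o(1)R.
\]
Therefore $\eps q'=\eps^{1/2}I_2+V(M+b\,\se+r)$, and in particular $\eps q'_{22}=\eps^{1/2}+S+r_{11}$. The Lipschitz bound on $\nabla\chi$ now gives $|b|\le C\eps^{-3}\rho^4|q'_{22}|\le CR$. Set $y=\int_0^1q'$ and $\bar b=\int_0^1b$. Using~\eqref{e.algebra}, we obtain
\begin{equation}\label{e.moments}
\begin{gathered}
\eps|y|\le CR,\qquad\eps y_{22}=S+o(1)R,\qquad\eps M\cdot y=2Q+S\bar b+o(1)R^2,\\
t_*\bxi(p)=\eps^2\big(Q+S\bar b+o(1)R^2\big).
\end{gathered}
\end{equation}

\textbf{Step 3.} We bound $\psi(q')$ from below. For $h\in\R^2$, let $\psi^h$ be the initial condition for the measure $\mu_0+e^{h_1}\delta_{v_1}+e^{h_2}\delta_{v_2}$. The map $h\mapsto\psi^h(q')$ is concave. At $h^*=(6/\eps,10/\eps)$, it has value $\psi(q')$ and gradient $-\eps^3\ell$. Moreover $q'-y\in\Q_2^*$, because for $\kappa\in\Q_2$,
\[
\la q'-y,\kappa\ra=\frac12\iint\big(q'(u)-q'(u')\big)\cdot\big(\kappa(u)-\kappa(u')\big)\dd u\dd u'\ge0.
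\]
Since $\psi^h$ is $\Q_2^*$-increasing, it follows that
\begin{equation}\label{e.concave}
\psi(q')\ge\psi^h(y)+\eps^3\ell\cdot(h-h^*)\qquad\text{for all }h\in\R^2.
\end{equation}
Choose $h_i=v_i\cdot yv_i-\eps^{-3/4}R$, and set $x=\rho^2y_{22}\le C\eps R$. As $y$ is a constant path,
\[
\psi^h(y)=-\E\log\Big(Z_0+\sum_{i=1,2}\exp\big(Y_i-\eps^{-3/4}R\big)\Big).
\]
Here $Z_0\ge e^{-x}$, $-\E\log Z_0=\varphi(x)$, and each $Y_i$ is a centered Gaussian of variance at most $CR/\eps$. We use the inequality $\log(1+a_1+a_2)\le(a_1^\lambda+a_2^\lambda)/\lambda$, valid for $a_1,a_2\ge0$ and $\lambda\in(0,1]$, with $\lambda=\eps^{1/2}$. It gives
\begin{equation}\label{e.negligible}
\psi^h(y)\ge\varphi(x)-2\eps^{-1/2}\exp\big(CR-\eps^{-1/4}R\big)=\varphi(x)-o(\eps^2).
\end{equation}

\textbf{Conclusion.} Since $\xi$ is quadratic, the critical value is $\psi(q')-t_*\bxi(p)$. We combine~\eqref{e.moments}, \eqref{e.concave} and~\eqref{e.negligible}. The terms $S\bar b$ cancel, and we get
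\[
\J_{t_*,q_*}(q',p)\ge\varphi(x)+\eps^2\big(Q-2U-o(1)R^2\big),\qquad x=\sqrt7\,\eps\,(S+o(1)R).
\]
If $S\ge11$, then $Q-2U\ge S^2$ and $\varphi\ge0$, so this bound is nonnegative for small $\eps$. If $S\le11$, then by~\eqref{e.algebra} and~\eqref{e.phi} it equals $\eps^2(U^2-2U+o(1))$. Finally, $U^2-2U\ge-1$.
\end{proof}

\section{Proofs of main results}\label{s.proofs}

For $z\in\Z$, let $\Gamma(z)$ be the set of slopes of martingale characteristics of $f$ from $z$.

\begin{proposition}\label{p.directional}
The set $\Gamma(z)$ is convex and compact. Let $v$ be a dyadic direction, and suppose that, along sequences satisfying~\eqref{e.segments},
\[
h_n^{-1}\big(f_{j_n}(z_n+h_nv)-f_{j_n}(z_n)\big)\to c.
\]
Then there is $\zeta\in\Gamma(z)$ with $\la\zeta,v\ra=c$.
\end{proposition}

\begin{proof}
Choosing between two martingale characteristics by an independent coin toss, revealed at time zero, gives a martingale characteristic. So $\Gamma(z)$ is convex. It is compact by Lemma~\ref{l.compact} with $j_n=\infty$ and $z_n=z$.

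For each $n$, apply Lemma~\ref{l.viscous} on the segment $[z_n,z_n+h_nv]$. Take $\nu_n$ so small that the quantity displayed in that lemma is at most $1/n$ on the segment, and that $|f_{j_n,\nu_n}-f_{j_n}|\le h_n/n$ there. By the mean value theorem, the segment contains a point $\tilde z_n$ such that
\[
\la(\partial_t,\nabla)f_{j_n,\nu_n}(\tilde z_n),v\ra\to c.
\]
Lemma~\ref{l.compact}, applied to the martingales $P^{\tilde z_n,\nu_n}$, provides $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
The set $\partial f(z)$ is nonempty by Lemma~\ref{l.max}. Let $\zeta\in\partial f(z)$. By Lemma~\ref{l.segments} with $g_j=f_j$, and by Proposition~\ref{p.directional}, the set $\Gamma(z)$ is nonempty and
\[
\la\zeta,v\ra\le f^\circ(z;v)\le\max_{\zeta'\in\Gamma(z)}\la\zeta',v\ra
\]
for every dyadic direction $v$. By density, the inequality between the outer terms holds for all $v\in\R\times L^2$. The Hahn--Banach theorem gives $\zeta\in\Gamma(z)$.

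Now let $\zeta=\lim_n(\partial_t,\nabla)f_{j_n}(z_{j_n})$, and let $v$ be a dyadic direction. If $h_n$ decreases fast enough, the segments $[z_{j_n},z_{j_n}+h_nv]$ lie in $\Z^{j_n}$ for large $n$, and the difference quotients converge to $\la\zeta,v\ra$. Proposition~\ref{p.directional} again gives $\la\zeta,v\ra\le\max_{\zeta'\in\Gamma(z)}\la\zeta',v\ra$, and so $\zeta\in\Gamma(z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.envelope}]
The statement on the support follows from~\eqref{e.X} and (M2). The last two identities in~\eqref{e.envelope} restate the definition of the slope. The two martingale properties give
\[
\E\la X_1-q,P_1\ra=t\int_0^1\E\la V(P_s),P_s\ra\dd s,\qquad\E\bxi(P_s)=\E\bxi(P_1).
\]
Taking the expectation of (M3) at $s=1$, we therefore get
\[
f(t,q)=\E\big[\psi(X_1)-\la X_1-q,P_1\ra+t\bxi(P_1)\big],
\]
which is the first identity. If $\xi$ is quadratic, then $V$ is linear. Hence $\E X_1=q+t\,\E V(P_1)$, which is~\eqref{e.bary}.

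Suppose that $f$ has Gateaux derivative $(a,p)$ at $(t,q)$. It belongs to $\partial f(t,q)$, so it is a slope by Theorem~\ref{t.main}. In particular $p\in\K$. Since $f$ is Lipschitz, its difference quotients converge uniformly over directions in the compact set $\W$. The right-hand side in Lemma~\ref{l.affine} is thus $o(h)$, and $a=\bxi(p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.converse}]
We show that the restriction of $g$ solves~\eqref{e.hjj} up to a small error. Here $V$ is linear and commutes with $\pi_j$, and $\theta=\bxi$.

By assumption, $\partial g(z)\subset\R\times\K$ for all $z$. Let $y\in\Q_2$ be a dyadic step path, and let $v=y-\pi_jy$. Lemma~\ref{l.max} and~\eqref{e.omega} give
\[
g^\circ(z;(0,\pm v))\le\max_{p\in\K}|\la p-\pi_jp,v\ra|\le\omega_j|v|.
\]
Integrating from $\pi_jy$ to $y$ and using density, we obtain
\begin{equation}\label{e.projection}
|g(t,y)-g(t,\pi_jy)|\le\omega_j|y-\pi_jy|\qquad\text{for all }(t,y)\in\Z.
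\end{equation}

Let $\phi$ be smooth on $\Z^j$, and suppose that $g-\phi$ has a local maximum on $\Z^j$ at $z=(t,x)$. Comparing the values at $z$ and $z-hv$ gives $\la(\partial_t,\nabla)\phi(z),v\ra\le g^\circ(z;v)$ for all $v\in\R\times\cL^j$. By Lemma~\ref{l.max} and separation in $\R\times\cL^j$, there is $(a,p)\in\partial g(z)$ such that $(\partial_t,\nabla)\phi(z)=(a,\pi_jp)$.

Let $P$ be a martingale characteristic of $g$ from $z$ with slope $(a,p)$. We have $|X_s-\pi_jX_s|\le|X_s-x|\le Cst$, where $C$ depends only on $\xi$. By (M3) and~\eqref{e.projection}, for small $s$,
\[
t\int_0^s\bxi(P_r)\dd r\le\phi((1-s)t,\pi_jX_s)-\phi(z)+C\omega_jst.
\]
Divide by $st$ and let $s\downarrow0$. By right-continuity, almost surely,
\[
\bxi(P_0)\le-a+\la\pi_jp,V(P_0)\ra+C\omega_j.
\]
Now $\E\bxi(P_0)=a$ by (M1), while $\E\la\pi_jp,V(P_0)\ra=\la\pi_jp,V(p)\ra=2\bxi(\pi_jp)$. Since $\pi_jp\in\K$, we conclude that
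\[
\partial_t\phi(z)-\sH(\nabla\phi(z))\le C\omega_j.
\]
At a local minimum, we compare the values at $z$ and $z+hv$ to find $(a,p)$. The same computation then gives the lower bound $-C\omega_j$. Thus $g-C\omega_jt$ is a subsolution and $g+C\omega_jt$ is a supersolution of~\eqref{e.hjj}. By Proposition~\ref{p.CX}, $|g-f_j|\le C\omega_jt$ on $[0,\infty)\times\Q^j$. Letting $j\to\infty$ gives $g=f$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.dirac}]
(1) If $\gamma$ is a Dirac mass, then $P_s=\E[P_1\mid\F_s]$ is deterministic. The converse is clear. On the event that $P$ is constant in time, (M2) and (M3) say that $(X_1,P_1)$ is a critical point with value $f(t,q)$.

(2) Let $\lambda<1$ be the product in the statement. The map $p\mapsto\nabla\psi(q+tV(p))$ is a contraction of $\K$. Let $\bar p$ be its fixed point. By (M2) and Jensen's inequality,
\[
\E|P_1-\bar p|\le\lambda\int_0^1\E|P_s-\bar p|\dd s\le\lambda\,\E|P_1-\bar p|.
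\]
Hence $P\equiv\bar p$. Existence follows from Theorem~\ref{t.main}.

(3) For $p,p'\in\K$, the quantity $\beta(p,p')=\bxi(p')-\bxi(p)-\la V(p),p'-p\ra$ is positive unless $p=p'$. The two martingale properties give $\E\beta(P_s,P_1)=0$. So $P_s=P_1$ almost surely for each $s$, and $P$ is constant by right-continuity. If the slope $(a,p)$ is a Gateaux derivative, Theorem~\ref{t.envelope} gives $\E\beta(p,P_1)=a-\bxi(p)=0$, so $P\equiv p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.example}]
Fix $\eps$ small enough, and normalize $\mu$ as explained in Section~\ref{s.example}. Part (1) follows from Lemmas~\ref{l.upper} and~\ref{l.lower}.

For part (2), consider the set of $(t,q)$ at which some critical value is at most $f(t,q)$. It is closed, because $\K$ is compact and $f$, $\psi$, $\nabla\psi$ and $V$ are continuous. By Lemmas~\ref{l.upper} and~\ref{l.critical}, it does not contain the point corresponding to $(t_*,q_*)$. Its complement is the required open set. There, Proposition~\ref{p.dirac}(1) shows that every martingale characteristic is almost surely non-constant. Finally, a Dirac mass on the graph of $\nabla\psi$ that satisfies~\eqref{e.bary} sits at a critical point, so it cannot satisfy the first identity in~\eqref{e.envelope}.
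\end{proof}

\end{document}
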